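\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title[Non-uniqueness for the BO-ZK equation]{Non-uniqueness and ill-posedness for the Benjamin-Ono-Zakharov-Kuznetsov equation below $H^{1/4}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the initial-value problem for the Benjamin-Ono-Zakharov-Kuznetsov equation is ill-posed in $H^s(\R^2)$ for every $s<1/4$. In particular it is ill-posed in $L^2(\R^2)$, although the $L^2$ norm is conserved and the scaling-critical index is $-1/4$. For a dense set of initial data we construct two solutions that differ at every positive time. Both are strong limits of smooth solutions, conserve the $L^2$ norm, and are H\"older continuous in space of every order less than one. The proof rests on an infinite chain of subharmonic instabilities, each of which triggers the next one at a lower frequency.
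\end{abstract}

\maketitle

\section{Introduction}

The Benjamin-Ono (BO) equation $u_t+\mathcal H\partial_x^2u+uu_x=0$ describes long internal waves in deep water (see \cite{be} and \cite{ono}). Adding a transverse dispersion of Zakharov-Kuznetsov (ZK) type leads to the Benjamin-Ono-Zakharov-Kuznetsov (BO-ZK) equation, which arises in the study of electromigration in thin conductors \cite{Jorge}, \cite{Latorre}. This paper concerns the initial-value problem (IVP)
\begin{equation}\label{bozk}
\begin{cases}
u_{t}+\mathcal{H}\partial_{x}^{2}u+u_{xyy}+uu_{x}=0, \quad (x,y)\in\R^2,\ t>0,\\
u(0,x,y)=\phi(x,y).
\end{cases}
\end{equation}
Here $u$ is real and $\mathcal H$ is the Hilbert transform in $x$, with symbol $-i\,\mathrm{sgn}\,\xi$. Smooth solutions conserve the $L^2$ norm. The scaling $u\mapsto\lambda u(\lambda^2t,\lambda x,\lambda^{1/2}y)$ makes $H^s(\R^2)$ subcritical for $s>-1/4$.

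We first review what is known about \eqref{bozk}. Esfahani and Pastor \cite{EP} showed that the flow map is not $C^2$ in any Sobolev space. This excludes a proof by contraction, but it does not exclude well-posedness. The energy method gives the following result of Cunha and Pastor \cite{CP1}.

\medskip
\noindent{\bf Theorem A.} {\em The IVP \eqref{bozk} is locally well-posed in $H^s(\R^2)$ for $s>2$, with a time of existence depending only on $\|\phi\|_{H^s}$.}
\medskip

In \cite{CP2} the same authors reached $s>11/8$ by the method of Koch and Tzvetkov \cite{KT}. Nascimento lowered the index to $5/4$ in \cite{N1}, and recently to $19/16$ in \cite{N2}. For the equation with the opposite relative sign of the two dispersive terms, Ribaud and Vento \cite{RV} developed a local theory in anisotropic spaces.

These works leave open how far the index can be lowered. The two parent equations are well-posed below $L^2$: the BO equation in $H^s(\R)$ for $s>-1/2$ (see \cite{IK}, \cite{KLV}), and the ZK equation in $H^s(\R^2)$ for $s>-1/4$ (see \cite{Ki}). An $L^2$ theory for \eqref{bozk} would be of particular value, because the quadratic part of its Hamiltonian is indefinite and the $L^2$ norm is the only known coercive conserved quantity. No rigorous lower bound for the admissible indices seems to be known; see the discussion in \cite[Section 1]{N2}.

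We show that there is no $L^2$ theory, and that well-posedness fails up to half a derivative above scaling. By a \emph{smooth solution} on an interval $I$ we mean a solution in $C(I;H^\infty(\R^2))$. Our main results are the following.

\begin{theorem}\label{main}
Let $0<T\le1$ and let $u^0$ be a smooth solution on $[0,T]$ with Schwartz initial data. Let $s_0<1/4$ and $\varepsilon_0>0$. There are two sequences $(u^k)$ and $(\tilde u^k)$ of smooth solutions on $[0,T]$ which converge in
$$C([0,T];H^s(\R^2)\cap C^\alpha(\R^2)),\qquad\text{for all } s<1/4\text{ and }0<\alpha<1,$$
and whose limits $u$ and $\tilde u$ have the following properties.
\begin{itemize}
\item[(i)] $u(0)=\tilde u(0)$.
\item[(ii)] $u(t)\neq\tilde u(t)$ for every $t\in(0,T]$.
\item[(iii)] $\|u(t)-u^0(t)\|_{H^{s_0}}+\|\tilde u(t)-u^0(t)\|_{H^{s_0}}\le\varepsilon_0$ for every $t\in[0,T]$.
\end{itemize}
In particular, $u$ and $\tilde u$ are distributional solutions of the same IVP, and both conserve the $L^2$ norm.
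\end{theorem}

\begin{theorem}\label{ill}
Let $s<1/4$ and $T>0$, and let $\mathcal O$ be a nonempty open subset of $H^s(\R^2)$. There is no continuous map from $\mathcal O$ to $\mathcal D'((0,T)\times\R^2)$ whose value at each $\phi\in\mathcal O\cap H^\infty$ agrees with the smooth solution of \eqref{bozk} as long as that solution exists. Thus \eqref{bozk} is not locally well-posed in $H^s(\R^2)$, whichever uniqueness class containing the smooth solutions is used.
\end{theorem}

The proof starts from a resonance of the symbol $\omega(\xi,\eta)=\xi(\eta^2-|\xi|)$:
$$\omega(2\zeta)=2\omega(\zeta)\qquad\text{for }\zeta=(3\mu^2,-\mu).$$
A wave of frequency $2\zeta$, the \emph{pump}, amplifies a small \emph{signal} of frequency $\zeta$. The pump only has to occupy a thin plate along the relative velocity of the two waves. Up to logarithms its amplitude is $\mu^{-2}$ and the area of the plate is $\mu^3$, so its $H^s$ norm is $\mu^{2s-1/2}$. This accounts for the index $1/4$. We put into the data one pump for each term of a rapidly increasing sequence $\mu_k$. After amplification, the $k$-th signal meets two small \emph{probes}. Their cubic interaction leaves behind a prescribed low-frequency wave, which is the seed of the $(k-1)$-th signal. The whole chain takes finite time, so a perturbation at infinite frequency reaches every finite frequency.

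Two points allow us to control this chain by energy estimates. First, each slice of the pump is focused at the moment when the signal passes through it, so that the Lipschitz norm of the pump is concentrated in a short time window. Second, the energy estimate for differences of solutions in $H_x^{-1/2}L^2_y$ has exactly the growth rate of the subharmonic instability.

The idea that errors may descend from infinitely small scales in finite time goes back to Lorenz \cite{Lo}. Cascades have recently been used to prove non-uniqueness for fluid equations, for instance in \cite{CoP}, \cite{Choi} and \cite{HQSZ}. Non-unique generalized solutions of periodic dispersive equations were constructed in \cite{Ch} and \cite{GMPR}, from approximations that solve forced equations. The shape of our pump is borrowed from the ``flying focus'' of laser physics \cite{Fr}, \cite{Tu}. The use of high-order approximate solutions to follow an instability is in the spirit of Grenier \cite{Gr}.

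\begin{remark}
The range $\alpha<1$ in Theorem \ref{main} is optimal, since the $L^2$ energy estimate gives uniqueness when $u_x\in L^1([0,T];L^\infty)$ (see \cite{CP2}). We do not claim that the Sobolev index $1/4$ is optimal, and we do not treat the range $1/4\le s\le19/16$. The resonance above uses the relative sign of the dispersive terms in \eqref{bozk}.
\end{remark}

The paper is organized as follows. Section \ref{prelim} introduces the pumps and proves energy estimates for solutions that contain them. Theorem \ref{main} is proved in Section \ref{sec3}, by induction on the number of pumps. Theorem \ref{ill} is deduced in Section \ref{sec4}.

\section{Notation and Preliminary Results}\label{prelim}

We write $\|\cdot\|$ for the norm of $L^2(\R^2)$, $\nabla=(\partial_x,\partial_y)$, $D=-i\partial$, and
$$\cL=\partial_t+\mathcal H\partial_x^2+\partial_x\partial_y^2=\partial_t-i\omega(D_x,D_y).$$
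We fix an even $\theta\in C_c^\infty((-2,2))$ with $0\le\theta\le1$ and $\theta=1$ on $[-1,1]$. We use the norms
$$
[f]=\sup_y\int\langle\xi\rangle|\mathcal F_xf(\xi,y)|\,d\xi+\|f_y\|_\infty,\qquad
\|f\|_*=\big\|\min(1,|D_x|^{-1/2})f\big\|.
$$
They satisfy
\begin{equation}\label{interp}
\|f\|_{W^{1,\infty}}\lesssim[f]\lesssim\|f\|_{H^3},\qquad \|f\|_{H^3}^2\lesssim\|f\|_*\|f\|_{H^7}.
\end{equation}

The first lemma provides the unstable mode.

\begin{lemma}\label{eigen}
For each $\delta\in(0,1)$ there are $K>0$, $\varsigma\in(1-\delta,1]$ and a Schwartz function $b_*\ne0$ on $\R$ such that
$$\frac{7i}{12K}\,b_*''+e^{-X^2}\,\overline{b_*}=\varsigma b_*.$$
\end{lemma}
\begin{proof}
Let $H_0=-\frac7{12K}\partial_X^2$ and $E=e^{-X^2}$. For $b_*=b_1+ib_2$ the equation is equivalent to $b_2=-(\varsigma+E)^{-1}H_0b_1$ and $H(\varsigma)b_1=0$, where
$$H(\varsigma)=H_0(\varsigma+E)^{-1}H_0+\varsigma-E.$$
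This self-adjoint operator has its essential spectrum in $[\varsigma,\infty)$, and $H(1)\ge0$. For large $K$, the form of $H(1-\delta)$ is negative on a fixed test function supported in $\{E>1-\delta/2\}$. The bottom of the spectrum is continuous in $\varsigma$. Hence it vanishes for some $\varsigma\in(1-\delta,1]$, and is then an eigenvalue. The identity $b_*=(\varsigma+iH_0)^{-1}(E\overline{b_*})$ shows that $b_*$ is a Schwartz function.
\end{proof}

The constants are chosen in the following order. First comes a small absolute constant $\epsilon>0$. Then we set $B=10^4/\epsilon$ and $\delta=\epsilon/(2300B)$, and take $K$ from Lemma \ref{eigen}. Next come large integers $M$ and $J$. The last choice is a large number $\mu_0$. Let $\mu_{k+1}=\mu_k^B$ and
\begin{gather*}
\ell_k=\log\mu_k,\qquad \Delta_k=\ell_k^{-1/2},\qquad \Lambda_k=\ell_k^{-1/4},\qquad t_k=\sum_{j>k}\Lambda_j,\\
\sigma_k=\mu_{k+1}^{-230},\qquad \gamma_k=\Delta_k^{-1}\log(1/\sigma_k),\qquad \rho_k=(K/\gamma_k)^{1/2}.
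\end{gather*}
Constants $C$ and implicit constants may depend on $u^0$, on $\epsilon$, $M$, $J$, and on orders of differentiation. They never depend on $k$ or $\mu_0$. We write $\mu_k^{o(1)}$ for a quantity bounded by $C\exp(C\ell_k^{3/4})$. Note that $t_0\to0$ as $\mu_0\to\infty$.

We now define the $k$-th pump, for $k\ge1$. When a single index $k$ is considered, we drop it and \emph{translate time so that $t_{k-1}$ is the origin}. Then $t_k$ becomes $z_0:=-\Lambda$. Set $z_1=z_0+\Delta$, $z_2=z_0+2\Delta$, and
$$
\Phi=3\mu^2x-\mu y-6\mu^4t,\qquad z=\frac{y}{6\mu^3},\qquad X=x-\frac y{6\mu}-4\mu^2t,\qquad S=\frac{4t-z}3.
$$
Both $e^{i\Phi}$ and $e^{2i\Phi}$ solve $\cL u=0$. Their group velocities are $(5\mu^2,6\mu^3)$ and $(8\mu^2,24\mu^3)$. The first motion preserves $X$ and $t-z$, and the second preserves $X$ and $S$.

Let $0\le\chi\le1$ be equal to $1$ on $[z_1,z_2]$ and supported within distance $\gamma^{-1}$ of this interval, with $|\chi^{(j)}|\lesssim\gamma^j$. Let
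$$\psi(z,X)=\Big(1+\frac{iz}{6\rho^2}\Big)^{-1/2}\exp\Big(-\frac{X^2}{\rho^2+iz/6}\Big),$$
which solves $\psi_z=\frac i{24}\psi_{XX}$. The pump is
$$
P=pe^{2i\Phi}+\bar pe^{-2i\Phi},\qquad p=\frac{i\gamma}{3\mu^2}\,\chi(S)\,\psi(z-S,X).
$$
Put $\Gamma(z)=\gamma\min\{1,\,3\rho\,\mathrm{dist}(z,\mathrm{supp}\,\chi)^{-1/2}\}$. Since $z-S=4(t-S)$ and $\gamma\rho\lesssim\ell^{3/4}$,
\begin{equation}\label{Gamma}
3\mu^2|p|\le\min\{\Gamma(t),\Gamma(z)\},\quad \exp\int_{z_1}^{z_2}\Gamma=\frac1\sigma,\quad \exp\int_{[-200,200]\setminus[z_1,z_2]}\Gamma\le\mu^{o(1)}.
\end{equation}
For $|z|\le200$, every derivative of $\mu^2p$ in the variables $(z,X,S)$ is bounded by $\mu^{o(1)}e^{-c\rho^2X^2}$. Hence, for $|t|\le2$ and $s\ge0$,
\begin{equation}\label{Pnorm}
\|P\|_{H^s}\le\mu^{2s-\frac12+o(1)},\qquad \|P\|_{C^\alpha}\le\mu^{2\alpha-2+o(1)},\qquad\|\nabla P\|_\infty\lesssim\Gamma(t)+\mu^{-1}.
\end{equation}

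In the original time variable we denote these functions by $P_k$ and $\Gamma_k$. The $k$-th pump acts during the window $[t_k+\Delta_k,t_k+2\Delta_k]$, so pumps of higher frequency act earlier. Let $E_k(I)=\exp\sum_{1\le j\le k}\int_I\Gamma_j$. By \eqref{Gamma},
\begin{equation}\label{Ek}
\begin{gathered}
E_k([-1,t_k+\Delta_k])\le\mu_k^{o(1)},\qquad E_k([t_k+2\Delta_k,1])\le\mu_k^{500},\\
E_k([-1,1])\le\sigma_k^{-1}\mu_k^{500}.
\end{gathered}
\end{equation}

By Theorem A, $u^0$ extends to a fixed interval $[-T',T]\subset[-1,1]$ with $T'>0$. Let $C_*=2+\sup_t([u^0(t)]+\|u^0(t)\|)$.

\begin{definition}
A real function $u\in C(I;H^\infty)$, where $I\subset[-1,1]$, is of \emph{class $k$} if
$$\Big[u(t)-\sum_{1\le j\le k}P_j(t)\Big]+\|u(t)\|\le C_*,\qquad t\in I.$$
It is \emph{strictly} of class $k$ if this holds with $C_*-1$ in place of $C_*$.
\end{definition}

The standard $H^m$ estimate for such solutions loses a power of $\sigma_k^{-1}$, which is too much for our purposes. Kato's local smoothing argument \cite{Ka} removes this loss. The complementary use of smoothing in $x$ and in $y$ also appears in \cite{N2}.

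\begin{lemma}\label{reg}
Let $u$ be a solution of class $k$ on $I$, let $t'\in I$, and let $m\ge2$ be an integer. Then
$$
\sup_I\|u\|_{H^m}\lesssim\|u(t')\|_{H^m}+\mu_k^{30m},\qquad
\sup_I\|\langle y\rangle^mu\|\lesssim\|\langle y\rangle^mu(t')\|+\sup_I\|u\|_{H^{2m}}.
$$
\end{lemma}
\begin{proof}
Write $\mu=\mu_k$, $\mathbf P=\sum_{j\le k}P_j$, $r=u-\mathbf P$ and $E=\sup_I\|u\|_{H^m}$. By subdivision we may assume that $|I|$ is small in terms of $m$ and $C_*$. We have
$$\|u\|_{W^{1,\infty}}\le\mu,\qquad\|\nabla^j\mathbf P\|_{L^2\cap L^\infty}\lesssim\mu^{2j},\qquad|\nabla\mathbf P|\le\mu^{12}\langle x\rangle^{-2}\langle y\rangle^{-2}.$$
Let $w=\partial^mu$ be a spatial derivative of order $m$. Then $\cL w+uw_x=f$, where $f=-[\partial^m,u]u_x$ satisfies $\|f\|\lesssim\mu E$. In the $L^2$ estimate for $w$ we substitute $u=\mathbf P+r$. The term $[\partial^m,r]r_x$ is bounded by $C\|r\|_{H^m}$. For $j\ge2$, interpolation gives
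$$\|\nabla^j\mathbf P\,\nabla^{m+1-j}r\|\lesssim\|r\|_{H^m}+\mu^{4m}.$$
Keeping the terms that contain $\nabla\mathbf P$, we obtain
\begin{equation}\label{Em}
E^2\lesssim\|u(t')\|_{H^m}^2+\mu^{8m+12}+\mu^{12}\|\langle x\rangle^{-1}\langle y\rangle^{-1}\nabla^mu\|^2_{L^2_IL^2}.
\end{equation}

The vector $\nabla\omega=(\eta^2-2|\xi|,2\xi\eta)$ vanishes only at the origin. For dyadic $R\ge1$ we can therefore decompose the region $|\xi|+\eta^2\sim R^2$ by finitely many smooth multipliers $\Pi=\pi(D_x/R^2,D_y/R)$, such that on the support of each one either $\pm\partial_\xi\omega\sim R^2$ or $\pm\partial_\eta\omega\sim R^3$. Schur's test gives $\|[u,\Pi]w_x\|\lesssim R\|\nabla u\|_\infty\|w\|$. Thus $w_R=\Pi w$ satisfies $\|(\cL+u\partial_x)w_R\|\lesssim\mu RE$.

In the first case, extend $|\partial_\xi\omega|$ from the support of $\Pi$ to a function $n\sim R^2$ with $|\partial_\xi n|\lesssim1$. We differentiate $\int\arctan(x)|w_R|^2$ in time. On the support of $\Pi$,
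$$\frac{\omega(\xi,\eta)-\omega(\xi',\eta)}{\xi-\xi'}=\pm n(\xi,\eta)+O(|\xi-\xi'|).$$
The derivatives of $\langle x\rangle^{-1}$ and $\langle x\rangle^{-2}$ have integrable Fourier transforms. Hence the contribution of $\omega(D)$ is, up to sign,
$$\big(n(D)\langle x\rangle^{-1}w_R,\langle x\rangle^{-1}w_R\big)+O(E^2).$$
This gives $R^2\|\langle x\rangle^{-1}w_R\|_{L^2_IL^2}^2\lesssim\mu RE^2$. In the second case we use $\arctan(y)$, with $n\sim R^3$ and errors $O(R^2E^2)$, and get $R^3\|\langle y\rangle^{-1}w_R\|_{L^2_IL^2}^2\lesssim\mu R^2E^2$. In both cases
$$\|\langle x\rangle^{-1}\langle y\rangle^{-1}w_R\|_{L^2_IL^2}\lesssim(\mu/R)^{1/2}E.$$
The pieces with $R\ge C\mu^{13}$ can thus be absorbed in the left side of \eqref{Em}. The remaining part of $w$ has norm $O(\mu^{26m})$. This proves the first estimate.

For a weight $\varphi(y)$ we have $\frac d{dt}\int\varphi u^2=-2\int\varphi'u_xu_y$. A dyadic decomposition in $y$ gives $\|\langle y\rangle^{m-1/2}\nabla u\|\lesssim\|\langle y\rangle^mu\|+\|u\|_{H^{2m}}$. The second estimate follows from Gronwall's lemma, after the usual truncation of the weight.
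\end{proof}

In the next lemma it is essential that $E_k(I)$ appears to the first power.

\begin{lemma}\label{diff}
Let $U$ be of class $k$ on $I$, and let $w$ be a real solution of $\cL w+\partial_x(Uw)=f$. For $t'\in I$,
$$\sup_I\|w\|_*\lesssim E_k(I)\Big(\|w(t')\|_*+\int_I\|f\|_*\,dt\Big).$$
\end{lemma}
\begin{proof}
By Duhamel's formula we may take $f=0$. Let $n(\xi)=\min(1,|\xi|^{-1})$ and $g=n(D_x)^{1/2}w$. Then $\frac d{dt}\|g\|^2=([U,\partial_xn(D_x)]w,w)$. For each fixed $y$ this is a quadratic form in $\mathcal F_xg$. Its kernel is that of multiplication by $iU$, multiplied by
$$N(\xi,\xi')=\frac{\xi'n(\xi')-\xi n(\xi)}{\sqrt{n(\xi)n(\xi')}}.$$
We have $|N|\lesssim\langle\xi-\xi'\rangle$, so $U-\sum P_j$ contributes $O(\|g\|^2)$. For the term $pe^{2i\Phi}$ of one pump, write $\xi-\xi'=6\mu^2+\vartheta$. Then
$$N(\xi,\xi')=-2\sqrt{\xi(6\mu^2-\xi)}\;\mathbf 1_{\{0<\xi<6\mu^2\}}\mathbf 1_{\{\xi'<0\}}+O(\mu\langle\vartheta\rangle).$$
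The remainder contributes at most $\mu^{-1+o(1)}\|g\|^2$, which is summable over the pumps. Let $g_\pm$ be the parts of $g$ with $\pm\xi>0$. The main term contributes at most
$$6\mu^2\|p\|_\infty\|g_+\|\,\|g_-\|=3\mu^2\|p\|_\infty\|g\|^2\le\Gamma(t)\|g\|^2,$$
because $g$ is real. The conjugate term obeys the same bound. Hence $|\frac d{dt}\|g\|^2|\le(2\sum_j\Gamma_j+C)\|g\|^2$.
\end{proof}

We end this section with two stability statements.

\begin{lemma}\label{compare}
Let $u$ be a solution strictly of class $k$ on $I$, and let $t'\in I$. Let $\phi\in H^\infty$ satisfy $\|\phi\|_{H^7}+\|u(t')\|_{H^7}\le\mu_k^{500}$ and
$$\kappa:=E_k(I)\|\phi-u(t')\|_*\le\mu_k^{-1000}.$$
Then the solution $u'$ with $u'(t')=\phi$ exists on $I$, is of class $k$, and satisfies $\sup_I\|u'-u\|_{H^3}\lesssim\kappa^{1/2}\mu_k^{250}$.
\end{lemma}
\begin{proof}
As long as $u'$ is of class $k$, the estimate follows from \eqref{interp}, Lemma \ref{reg}, and Lemma \ref{diff} with $U=(u+u')/2$. Its right side is small. Theorem A and a continuity argument complete the proof.
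\end{proof}

\begin{lemma}\label{crude}
Let $|I|\le2$, $\sup_I\|U\|_{H^6}\le\mu^{C_1}$ and $\int_I\|\nabla U\|_\infty dt\le C_1\log\mu$. There is $C_2=C_2(C_1)$ such that the following holds for $M>C_2$ and large $\mu$. If
$$\sup_I\|\cL U+UU_x\|_{H^3}+\|\phi-U(t')\|_{H^3}\le\mu^{-M},$$
then the solution with $u(t')=\phi$ exists on $I$, and $\sup_I\|u-U\|_{H^3}\le\mu^{C_2-M}$.
\end{lemma}
\begin{proof}
Let $e=u-U$. As long as $\|e\|_{H^3}\le1$, the energy method gives, for $0\le j\le3$,
$$\Big|\frac d{dt}\|e\|_{H^j}\Big|\lesssim(1+\|\nabla U\|_\infty)\|e\|_{H^j}+\mu^{C_1}\|e\|_{H^{j-1}}+\mu^{-M},$$
where the middle term is absent for $j=0$. Apply Gronwall's lemma for $j=0,\dots,3$ in turn, and use continuity.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec3}

We construct smooth solutions $u^k$ and $\tilde u^k$ on $I_k=[-t_k,T]$ with the following properties.
\begin{itemize}
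\item[(H1)] Both satisfy $\|u\|_{H^m}+\|\langle y\rangle^mu\|\le C_m\mu_k^{60m}$ on $I_k$, for all $m\ge2$.
\item[(H2)] There is a real function $G_k$ such that
$$\|\tilde u^k(t_k)-u^k(t_k)-\sigma_k\partial_xG_k\|\le\sigma_k\mu_{k+1}^{-1}.$$
It satisfies $\|\langle x,y\rangle^mG_k\|\le C_m\mu_k^{4m}$ for all $m\ge0$, and $\widehat{G_k}$ is supported in $\{|\xi|\le\mu_k^3,\ \mu_k/2\le|\eta|\le2^{J+2}\mu_k\}$.
\item[(H3)] For $k\ge1$, both $e=u^k-u^{k-1}-P_k$ and $e=\tilde u^k-\tilde u^{k-1}-P_k$ satisfy $\|e\|_{H^{1/4}}+[e]\le\mu_k^{-1/6}$ on $I_k$.
\item[(H4)] For $k\ge1$ and $t\in[t_{k-1},T]$, we have $\|\tilde u^k(t)-u^k(t)\|\ge\mu_k^{-700}$.
\end{itemize}
The constants $C_m$ are independent of $k$. By (H3) and \eqref{Pnorm}, both solutions are strictly of class $k$. For $k=0$ we take $\tilde u^0=u^0$ and $G_0=0$.

Fix $k\ge1$ and suppose that the construction has been done up to $k-1$. We translate time as in Section \ref{prelim} and write
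\begin{gather*}
v=u^{k-1},\qquad\tilde v=\tilde u^{k-1},\qquad G=G_{k-1},\qquad\mu_-=\mu_{k-1},\qquad\sigma_-=\sigma_{k-1}=\mu^{-230},\\
L=\mu^\epsilon=\mu_-^{10^4},\qquad\lambda=L^3.
\end{gather*}
The notation $f\lessapprox g$ means $f\le\lambda^Cg$ with an \emph{absolute} exponent $C$, once $\mu_0$ is large. Finitely many such exponents occur. We choose $\epsilon$ so that $\lambda^C\le\mu^{1/10}$ for all of them.

Let $V$ be the product of $v$ with a time cutoff varying on the scale $\Delta$, equal to $1$ on $I_k\cap\{t\le\Delta\}$ and supported in the interior of $I_{k-1}\cap\{t\le2\Delta\}$. Since $2\Delta\le\Delta_{k-1}$, the support of $V$ precedes all the windows of $v$. By \eqref{Pnorm}, \eqref{Ek}, (H1) and the equation,
\begin{equation}\label{V}
\begin{gathered}
\exp\Big(C\int\|\nabla V\|_\infty dt\Big)\le\mu^{o(1)},\qquad\|\nabla^{j+1}V\|_\infty\lesssim\lambda^j\quad(j\ge1),\\
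\|V\|_\infty+\|V\|_{L^1_yL^\infty_{t,x}}+\|V\|_{L^1_yL^2_xL^\infty_t}\le\lambda.
\end{gathered}
\end{equation}
We shall construct approximate solutions of
\begin{equation}\label{heq}
\cL h+\partial_x\big(Vh+\tfrac12h^2\big)=0
\end{equation}
which contain the pump $P$. They come in two versions, with and without a signal.

\subsection{Envelopes}

For functions of $(t,x,y)\in\R^3$ let
$$\|f\|_\circ=\sup_y\|f\|_{L^2_{t,x}},\qquad\|f\|_\bullet=\sup_y\|f\|_{L^2_xL^\infty_t}.$$
A function is \emph{negligible} on a set if its restriction to that set, and the restriction of each of its derivatives, has $\|\cdot\|_\circ$ norm $O(\mu^{-n})$ for every $n$. It \emph{lives in} a set if it is negligible on the complement. For example, $v$ and $\tilde v$ live in $\{|y|\le\lambda\}$. From now on, identities and inequalities are understood modulo negligible terms.

We call $f$ \emph{slow} if there is an exponent $C$ such that
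$$\|\partial_t^i\nabla^jf\|_\circ\le C_{ij}\,\mu^C(\mu^2\lambda)^i\lambda^j\qquad\text{for all }i,j.$$
The functions $p$ and $V$ are slow. An \emph{envelope} is a sum $\sum_\nu e^{i\nu\mu^3t}f_\nu$ with uniformly slow $f_\nu$, where the \emph{offsets} $\nu$ belong to $\lambda^{-8}\Z$ and satisfy $|\nu|\le C\mu_-$. Products and conjugates of envelopes are envelopes.

Modulo a negligible term, a slow function has its spectrum in the box $|\tau|\le\mu^2\lambda^2$, $|\xi|,|\eta|\le\lambda^2$. Thus different offsets have disjoint time frequencies. For envelopes, Bernstein's inequality gives
\begin{equation}\label{bern}
\|f\|_\infty\lessapprox\sup_{t,y}\|f\|_{L^2_x}\lessapprox\min\{\mu\|f\|_\circ,\ \|f\|_\bullet\}.
\end{equation}

We look for $h$ as a finite sum $\sum_mh_me^{im\Phi}$ of \emph{modes}, where the $h_m$ are envelopes and $h_{-m}=\overline{h_m}$. Put
$$F_m=Vh_m+\tfrac12\sum_nh_nh_{m-n}\quad(m\ge1),\qquad F_0=\tfrac12\sum_n|h_n|^2.$$
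For $m\ge1$ let $\Xi=3m\mu^2+\xi$. On the $m$-th envelope, $\partial_x$ has symbol $i\Xi$ and $\cL$ has symbol
$$i\Omega_m,\qquad\Omega_m=\tau-6m\mu^4+\Xi^2-\Xi(\eta-m\mu)^2.$$
At the origin $\Omega_m=-3m(m-1)(m-2)\mu^4$. For $m=1,2$ we have the factorization $\Omega_m=\Xi\,e_m\,(\eta-\eta_m)$, where
$$\kappa_m=\Big(\Xi+\frac{\tau-6m\mu^4}\Xi\Big)^{1/2},\qquad\eta_m(\tau,\xi)=m\mu-\kappa_m,\qquad e_m=m\mu+\kappa_m-\eta.$$
Let $\cT_m=\partial_y-i\eta_m(D_t,D_x)$, and for $m\ge3$ let $\mathcal E_m$ be the multiplier $-\Xi/\Omega_m$. Then \eqref{heq} follows from the system
\begin{equation}\label{system}
\begin{gathered}
\cL h_0+\partial_x(Vh_0)=-\partial_xF_0,\qquad\cT_mh_m=-ie_m^{-1}F_m\quad(m=1,2),\\
h_m=\mathcal E_mF_m\quad(m\ge3).
\end{gathered}
\end{equation}
We cut off each symbol smoothly, in the variables on which it depends, to $|\tau|\le c\mu^4$, $|\xi|\le c\mu^2$, $|\eta|\le c\mu$. This has a negligible effect on envelopes. The operators $\mathcal E_m$ and $e_m^{-1}$ then have Schwartz kernels at the scale $(\mu^{-4},\mu^{-2},\mu^{-1})$, with $L^1$ norms $O(\mu^{-2})$ and $O(\mu^{-1})$. On the spectrum of a term with offset $\nu$,
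\begin{equation}\label{sym1}
\eta_m=-\frac\nu{6m^2}+O(\lambda^2\mu^{-1}),\qquad e_m^{-1}=\frac1{2m\mu}+O(\lambda^2\mu^{-2}).
\end{equation}
The remainders obey the same bounds after differentiation at the scale of the spectral box. With $\tau=\varpi-4\mu^2\xi$, Taylor's formula gives more precisely
\begin{equation}\label{sym2}
6\mu^3\eta_m=-\mu^2\xi-\frac\varpi{m^2}-c_m\xi^2+\frac{\xi\varpi}{2m^3\mu^2}+O\Big(\frac{|\xi|^3}{\mu^2}+\frac{\varpi^2}{\mu^4}\Big),
\end{equation}
where $c_1=7/12$ and $c_2=1/24$. In the coordinates $(z,X,t-z/m^2)$, the variables $\xi$ and $\varpi$ are dual to the last two, and therefore
\begin{equation}\label{sym3}
6\mu^3\cT_m=\partial_z-ic_m\partial_X^2+O\big(\mu^{-2}|\xi\varpi|+\mu^{-2}|\xi|^3+\mu^{-4}\varpi^2\big).
\end{equation}

Let $\Theta=\theta(t)\theta(z/100)$. The amplification is described by the real-linear operator $\tilde\cT$ and the weight $\cG$ given by
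$$\tilde\cT f=\cT_1f+\frac i{2\mu}\Theta p\bar f,\qquad\cG(z)=\exp\Big(-\int_z^\infty\Gamma\,\mathbf 1_{[-200,200]}\Big).$$
By \eqref{Gamma}, $1\le\cG^{-1}\le\mu^{o(1)}/\sigma$ everywhere, and $\cG\le\sigma$ for $z\le z_1$. Since $|\partial_y\log\cG|\le\mu^{-2}$, estimates that are local in $y$ remain valid with weights $\cG^{-i}$. This applies to \eqref{bern}, to the multiplier bounds, and to Lemma \ref{zero} below.

We solve the equations for the modes $1$ and $2$ as evolutions in $y$. The \emph{centered} inverse of $\cT_m$ gives the solution that vanishes at $z=z_0$. The \emph{retarded} inverse gives the solution that vanishes for $z\le-200$. For $\tilde\cT$ we use only the retarded inverse.

\begin{lemma}\label{transport}
These inverses map envelopes $f$ supported in $|z|\le200$ to envelopes. The operator $\cT_m^{-1}$ preserves each offset $\nu$, and $\tilde\cT^{-1}$ preserves each pair $\pm\nu$. Moreover the following hold.
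\begin{itemize}
\item[(a)] The solution $g$ satisfies $\|\cG^{-i}g\|_\circ\le\|\cG^{-i}f\|_{L^1_yL^2_{t,x}}\lesssim\mu^3\|\cG^{-i}f\|_\circ$. Here $i=0$ for the centered inverses and $i\ge1$ for the retarded ones.
\item[(b)] The value of $g$ at $(t,X,z)$ depends only on the values of $f$ at points $(t',X',z')$ with $z'$ between the initial level and $z$, and
$$|t-t'-(z-z')/m^2|\le\mu^{-1/2},\qquad|X-X'|\le C\mu\mu_-|z-z'|+\mu^{1/2}.$$
Here $m=1$ for $\tilde\cT$. The same statement holds for the dependence on data prescribed at a level $z'$.
\end{itemize}
\end{lemma}
\begin{proof}
The group $e^{iy\eta_m}$ is unitary on $L^2_{t,x}$. By \eqref{Gamma}, the extra term of $\tilde\cT$ adds at most $\Gamma(z)\|g\|_{L^2_{t,x}}$ to $\frac d{dz}\|g\|_{L^2_{t,x}}$. This proves (a). The same estimate applies to the system for $(g_\nu,g_{-\nu})$ after differentiation by $\mu^{-2}\partial_t$ and $\partial_x$, since these derivatives cost only powers of $\ell$ when they fall on $p$. The $y$ derivatives are read off from the equation. Hence $g$ is an envelope.

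For (b), cut off $e^{iy\eta_m}$ to $|\varpi|\le C\mu^3\mu_-$ and $|\xi|\le2\lambda^2$. By \eqref{sym2}, the rays satisfy
\begin{equation}\label{rays}
\frac{dt}{dz}=\frac1{m^2}+O(\lambda/\mu),\qquad\frac{dX}{dz}=-\frac\varpi{2m^3\mu^2}+O(\lambda^4).
\end{equation}
By non-stationary phase, the kernel is negligible outside the region in (b), even with the smaller margins $\mu^{-2/3}$ and $\mu^{1/3}$. For $\tilde\cT$, expand the solution in its Duhamel series. The $n$-th term has relative size at most $(C\ell)^n/n!$, so the terms with $n>\ell^2$ are negligible. In each of the other terms the margins are added at most $\ell^2+1$ times.
\end{proof}

The zero mode is solved as an evolution in time. Let $\cS(t,t')$ be the propagator of $\cL g+\partial_x(Vg)=0$, and put
$$\cR_\pm f=\theta(t/2)\int_{\mp\infty}^t\cS(t,t')\,\partial_xf(t')\,dt'.$$

\begin{lemma}\label{zero}
Let $f$ be a real envelope supported in $\mathrm{supp}\,\Theta$. Then $g=\cR_\pm f$ is an envelope with the same offsets, and
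$$\|g\|_\circ\lesssim\|g\|_\bullet\lessapprox\sup_y\|f\|_{L^1_{t,x}}.$$
The function $g(t,\cdot,y)$ depends only on $f(t',\cdot,y')$ with $|y-y'|\le\lambda^5$ and $\pm(t-t')\ge0$. If $0$ is not an offset of $f$, then $g$ is negligible in every open region of the $(t,y)$ plane where $f$ is negligible.
\end{lemma}
\begin{proof}
By \eqref{V} and the energy method,
$$\|g\|_{L^\infty_tH^m}\le\mu^{o(1)}\sum_{j\le m}\lambda^{m-j}\|f_x\|_{L^1_tH^j}.$$
For the offset $0$, the time derivatives are bounded by using the equation. For an offset $\nu\ne0$ we integrate by parts repeatedly in $t'$. Each step gains a factor $\mu^{-1/2}$, and the boundary terms are local in $(t,y)$. This proves that $g$ is an envelope, and also the last assertion.

Let $\varphi(y)$ take values in $[-n\ell,0]$ and vary on the scale $\lambda^5$. For $|t|\le2$,
\begin{equation}\label{weight}
\frac d{dt}\int e^{2\varphi}g^2=-4\int\varphi'e^{2\varphi}g_xg_y-\int e^{2\varphi}V_xg^2+2\int e^{2\varphi}gf_x.
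\end{equation}
The same holds for all $t$ if the factor $\theta(t/2)$ is omitted. The spatial spectrum of $e^\varphi g$ lies in $|\xi|,|\eta|\le\lambda^2$, so the first term on the right is at most $Cn\ell\lambda^{-1}\int e^{2\varphi}g^2$. Since $n$ is arbitrary, Gronwall's lemma gives the domain of dependence. To prove the estimate we may now restrict $f$ to a strip of width $\lambda^6$. There, Bernstein's inequality and the energy estimate give $\|\partial_tg\|_{L^1_tH^1}\lessapprox\sup_y\|f\|_{L^1_{t,x}}$, and the left side controls $\|g\|_\bullet$.
\end{proof}

\subsection{The signal and the probes}

The signal $A$ is the solution of
$$\tilde\cT A=0,\qquad A|_{z=z_1}=c_A\,b_*(X/\rho)\,\theta\big(\mu^2(t-z_1)/L\big),\qquad c_A=\sigma\mu^{-9}L^{-1/2}.$$
As in Lemma \ref{transport}, and using \eqref{Gamma} for $z<z_1$, we see that $A$ is slow and
\begin{equation}\label{Abound}
\|\cG^{-1}(\mu^{-2}\partial_t)^i\partial_x^jA\|_\circ\le\mu^{-10+o(1)}.
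\end{equation}
The next lemma shows that this upper bound is nearly attained.

\begin{lemma}\label{flux}
The function $\mathfrak m(x)=\int\theta(\mu^2t/\lambda)|A(t,x,0)|^2dt$ satisfies $|\mathfrak m^{(j)}|\le\mu^{-20+o(1)}$ for each $j$, and
$$\mathfrak m(x)\ge\mu^{-20}L^{-2}\qquad\text{for }|x|\le2L^{1/2}.$$
\end{lemma}
\begin{proof}
The upper bounds follow from \eqref{Abound}. Let $b(z,X)$ solve
$$b_z=\tfrac{7i}{12}b_{XX}+\gamma\chi(z)e^{-X^2/\rho^2}\,\bar b,\qquad b(z_1,X)=b_*(X/\rho).$$
By Lemma \ref{eigen}, $b=e^{\varsigma\gamma(z-z_1)}b_*(X/\rho)$ on $[z_1,z_2]$. Also $\int_{z_2}^\infty\gamma\chi\le1$ and $\sigma^\delta=L^{-1/10}$. Hence, for $z_1\le z\le0$,
$$\|b(z)\|_{H^m}+\|Xb(z)\|_{L^2}\le\mu^{o(1)}\frac{\cG(z)}\sigma,\qquad\|b(0)\|_{L^2}\ge\frac{2L^{-1/5}}\sigma.$$
It follows that $\|b(0)\|_{L^2(|X|\le L)}\ge L^{-1/5}/\sigma$.

Let $A^*=c_Ab(z,X)\theta(\mu^2(t-z)/L)$. On its support $|S-z|\lesssim L\mu^{-2}$, and in \eqref{sym3} the variable $\varpi$ has size $\mu^2/L$. Therefore $6\mu^3\tilde\cT A^*$ has norm at most $\mu^{-10+o(1)}L^{-1}\cG(z)$ in $H^1_xL^2_t$. By the estimate of Lemma \ref{transport} and Sobolev's inequality in $x$,
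$$\sup_x\|(A-A^*)(\cdot,x,0)\|_{L^2_t}\le\mu^{-10+o(1)}L^{-1}.$$
At $y=0$ we have $X=x-4\mu^2t$. For $|x|\le2L^{1/2}$ this gives
$$\|A^*(\cdot,x,0)\|_{L^2(\mu^2|t|\le L)}\ge\frac{c_A}{2\mu}\|b(0)\|_{L^2(|X|\le L)}\ge\tfrac12\mu^{-10}L^{-7/10}.$$
The two estimates prove the lower bound.
\end{proof}

The periodization of $G$ in $y$, with period $16\pi\lambda^8$, has the form
\begin{equation}\label{per}
\mathrm{Re}\sum_{\nu\in\mathcal I}g_\nu(x)e^{i\nu y/8},\qquad\mathcal I=\lambda^{-8}\Z\cap[4\mu_-,2^{J+5}\mu_-].
\end{equation}
By (H2), it agrees with $G$ on $|y|\le\lambda^8$, and $g_\nu$ is negligible for $|x|\ge L^{1/2}$. Define
$$
q_{1,\nu}=\mu^{-9}\theta(x/\lambda)\theta(\mu^2t/\lambda),\qquad q_{2,\nu}=\frac{\nu\,\theta(x/L^{1/2})\,g_\nu(x)}{12\mu^{20}\,\mathfrak m(x)}\,A(t,x,0).
$$
By Lemma \ref{flux} these functions are slow, their norms in $L^2_{t,x}$ are $\lessapprox\mu^{-10}$, and
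\begin{equation}\label{design}
\frac{12}{\mu\nu}\int q_{2,\nu}\,q_{1,\nu}\,\overline{A(t,x,0)}\,dt=\mu^{-30}g_\nu(x).
\end{equation}
The probes are the envelopes $Q_m=\sum_{\nu\in\mathcal I}Q_{m,\nu}$, for $m=1,2$, where
$$\cT_mQ_{m,\nu}=0,\qquad Q_{m,\nu}|_{y=0}=e^{i\nu\mu^3t}q_{m,\nu}.$$
They satisfy $\|Q_m\|_\circ\lessapprox\mu^{-10}$.

\subsection{Approximate solutions}

We write $h=P+r$ and take $r$ to be a polynomial in two real parameters:
$$r=\sum_{i,j}a^i\beta^jr^{ij},\qquad r^{ij}=\sum_mr^{ij}_me^{im\Phi}.$$
We also put $h^{00}=P+r^{00}$. With $F_m$ computed from $h$, define $\cN(r)$ by
\begin{equation}\label{N}
\begin{aligned}
\cN(r)_0&=-\cR\,\Theta F_0,\\
\cN(r)_1&=aA+\beta Q_1-\cT_1^{-1}\,i\Theta\Big(e_1^{-1}F_1-\frac{p\,\overline{r_1}}{2\mu}\Big),\\
\cN(r)_2&=\beta Q_2-\cT_2^{-1}\,\Theta\big(\cT_2p+ie_2^{-1}F_2\big),\\
\cN(r)_m&=\Theta\,\mathcal E_mF_m,\qquad m\ge3.
\end{aligned}
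\end{equation}
The operators act on the coefficient of $a^i\beta^j$ according to the following rules.
\begin{itemize}
\item If $i=0$, the inverses $\cT_m^{-1}$ are centered, and
$$\cR f=\cR_-\big(\theta(y/\mu)f\big)+\cR_+\big((1-\theta(y/\mu))f\big).$$
\item If $i\ge1$, then $\cT_1^{-1}$ is replaced by $\tilde\cT^{-1}$, the inverse $\cT_2^{-1}$ is retarded, and $\cR=\cR_+$. In addition, each $\Theta$ displayed in \eqref{N} is multiplied by a cutoff that vanishes for $t\le z_0-\Delta/10$ and equals $1$ for $t\ge z_0-\Delta/20$.
\end{itemize}
Thus the amplifying term $p\overline{r_1}$ is kept exactly for $i\ge1$. It is omitted for $i=0$, where it will turn out to be negligible. The use of $\cR_-$ ensures that, without the signal, the high-frequency waves leave nothing behind near $y=0$.

Let $r^{(0)}=0$, $r^{(n+1)}=\cN(r^{(n)})$, and
$$\tn r=\sum_{i,j}\Big(\|\cG^{-i}r_0^{ij}\|_\bullet+\sum_{m=1,2}\|\cG^{-i}r_m^{ij}\|_\circ+\mu\sum_{m\ge3}\|\cG^{-i}r_m^{ij}\|_\circ\Big).$$
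The iterate $r^{(n)}$ has only modes with $|m|\le2^{n+1}$.

\begin{lemma}\label{contr}
We have $\tn{\cN(0)}\lessapprox\mu^{-4}$. The linear part of $\cN$ has norm $\lessapprox\mu^{-1}$, and its bilinear part has norm $\lessapprox\mu^3$. Consequently, for $n\le J$,
$$\tn{r^{(n)}}\lessapprox\mu^{-4},\qquad\tn{r^{(n+1)}-r^{(n)}}\le\mu^{-n/2}.$$
\end{lemma}
\begin{proof}
In the region $|z|\le200$, the definition of $p$ and \eqref{sym3} give
$$\|p\|_\circ+\|p\|_\infty\lessapprox\mu^{-2},\qquad\sup_{x,y}\|p\|_{L^2_t}\lessapprox\mu^{-3},\qquad\|\cT_2p\|_{L^1_yL^2_{t,x}}\lessapprox\mu^{-4}.$$
By Lemmas \ref{transport} and \ref{zero}, a term $fg$ of $F_m$ contributes to $\tn{\cN(r)}$, up to a factor $\lambda^C$, at most
$$
\begin{cases}
\|f\|_\circ\|g\|_\circ,&m=0,\\
\mu^{-1}\|fg\|_{L^1_yL^2_{t,x}}\lesssim\mu^2\|fg\|_\circ,&m=1,2,\\
\mu^{-1}\|fg\|_\circ,&m\ge3.
\end{cases}
$$
We omit the weights $\cG^{-i}$, which are multiplicative. Together with \eqref{bern}, this gives the bilinear bound. It also gives the bound for $\cN(0)$, because $\|Vp\|_{L^1_yL^2_{t,x}}\lessapprox\mu^{-3}$ by \eqref{V}.

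The linear terms in the modes $m=0$ and $m\ge3$ are $\lessapprox\mu^{-2}\tn r$. In the modes $1$ and $2$, the linear terms come from
$$Vr_m,\qquad\bar p\,r_{m+2},\qquad p\,r_0,\qquad\big(e_1^{-1}-(2\mu)^{-1}\big)(p\overline{r_1}).$$
Each contributes $\lessapprox\mu^{-1}\tn r$. For the first we use \eqref{V}, and for the second the factor $\mu$ in the norm. For the third we use $\|pr_0\|_\circ\lessapprox\mu^{-3}\|r_0\|_\bullet$, and for the fourth \eqref{sym1}. The bounds on the iterates follow by induction.
\end{proof}

We next locate the various terms in the region $|z|\le200$. The zero mode counts as even.

\begin{lemma}\label{support}
For each iterate $r=r^{(n)}$ with $n\le J$, the following statements hold.
\begin{itemize}
\item[(a)] The odd modes live in $|t-z|\le\mu^{-1/3}$. The term $h^{00}$ has only even modes, and $r^{10}$ has only odd modes. Both have only the offset $0$.
\item[(b)] The nonzero modes of $h$ live in $t\le\max(z,z/4)+\mu^{-1/3}$. For $|t|\le2$, all modes live in $|z|\le20$.
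\item[(c)] In the slab $|z-z_0|\le5\Delta$, the odd modes of $r^{0j}$ live in $|X|\ge\mu\mu_-\Lambda$, and those of $r^{1j}$ live in $|X|\le C\mu\mu_-\Delta$.
\item[(d)] The nonzero modes of $h^{00}$ live in $z_0\le S\le z_0+3\Delta$. The even modes of $r^{1j}$ live in $\{z\ge z_0+5\Delta,\ S\ge z_0+4\Delta\}$. For all $i\ge1$, the even modes of $r^{ij}$ live in $S\ge z_0-\Delta/9$.
\item[(e)] The terms $r^{0j}$ are negligible in $\{t\ge\Delta/2,\ |y|\le\mu/2\}$.
\end{itemize}
\end{lemma}
\begin{proof}
We argue by induction on $n$. A product lives where each of its factors lives. By Lemmas \ref{transport} and \ref{zero}, the operators in \eqref{N} act on these sets as follows. The modes $m\ge3$ do not move. The mode $1$ moves with $t-z$ constant, and the mode $2$ with $S$ constant. The mode $0$ moves with $z$ constant, and $\cR_+$ can only increase $S$. Each step adds a margin $O(\mu^{-1/2})$ in $t$ and $z$. There are at most $J$ steps, so the margins are absorbed by starting from slightly stronger statements, for example with $6\Delta$ in place of $5\Delta$.

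Statement (a) holds for $A$ and $Q_1$, and an odd product has an odd factor. This proves (a).

A product with nonzero mode has a factor with nonzero mode. The first set in (b) contains the sets where $p$, $Q_2$ and the odd modes live. It is preserved by motion with $S$ constant, both upwards and, within $z\le z_0$, downwards. A source with an odd factor has $|S|\le2+o(1)$, because of (a) and the cutoff $\Theta$. So the nonzero even modes live in $|S|\le3$. This gives the rest of (b).

By \eqref{rays}, $Q_{1,\nu}$ lives within distance $\mu^{1/2}$ of $X=-\mu\nu z/2$. Since $\nu\ge4\mu_-$, in the slab it lives in $|X|\ge\frac32\mu\mu_-\Lambda$. The centered inverse uses only sources in the slab, and moves them by $O(\mu\mu_-\Delta)$ in $X$. As $\Delta/\Lambda\to0$, the first half of (c) follows.

We prove the second half of (c) together with the claim that the even modes of $r^{1j}$ are negligible for $z\le z_0+5\Delta$. The signal $A$ satisfies (c) by Lemma \ref{transport}. Each source for $r^{1j}$ contains exactly one factor $r^{1j'}$. For $z\le z_0+5\Delta$ this factor is odd by induction. The time cutoff then confines the source to the slab, and it lives in $|X|\le C\mu\mu_-\Delta$. If the source is even, its other factor is an odd mode of some $r^{0j''}$, and the product is negligible. The retarded inverses preserve both statements.

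It follows that an even source for $r^{1j}$ with odd factors lives where $S\approx z\ge z_0+5\Delta$. Likewise, for $i\ge1$, a source for $r^{ij}$ with an odd factor lives where $S\approx t\ge z_0-\Delta/10$. The operators acting on the even modes with $i\ge1$ do not decrease $S$, and those acting on the nonzero modes of $h^{00}$ preserve it. This proves (d).

For the nonzero modes, (e) follows from (b). The source of $\cR_+$ vanishes on $|y|\le\mu$. The operator $\cR_-$ only uses sources at later times and within distance $\lambda^5$. So the zero mode of $r^{0j}$ in the $n$-th iterate is negligible for $t\ge\Delta/2$ and $|y|\le\mu-2n\lambda^5$.
\end{proof}

By (a), (c) and (d), the products $p\,\overline{r_1^{0j}}$ are negligible. By (b), the factor $\theta(z/100)$ in $\Theta$ plays no role. From now on we take
$$r=r^{(J)},\qquad a=\mu^{-120},\qquad\beta=\mu^{-40},\qquad h=P+\theta(z/100)\,r.$$
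Let $h^\flat$ be the same function with $a=0$, and let $w=h-h^\flat$. We choose $J$ large in terms of $M$. By \eqref{system} and Lemma \ref{contr}, $h^\flat$ solves \eqref{heq} on $I_k$, and $h$ solves it on $I_k\cap\{t\ge z_0\}$, with errors $O(\mu^{-2M})$ in $L^\infty_tH^6$. By \eqref{bern}, $\sup_{t,y}\|r_m\|_{L^2_x}\lessapprox\mu^{-3}$. Hence
\begin{equation}\label{small}
\|h-P\|_{H^{1/4}}+[h-P]\lessapprox\mu^{-1},
\end{equation}
and the same holds for $h^\flat$.

\subsection{The cubic interaction}

The next lemma shows that the signal leaves behind the seed of the preceding generation.

\begin{lemma}\label{deposit}
The zero mode of $w$ satisfies
$$\big\|\theta(y/\lambda^7)\,w_0(\Delta)-\sigma_-\,\cS(\Delta,0)\,\partial_xG\big\|\lessapprox\sigma_-\mu^{-1}.$$
\end{lemma}
\begin{proof}
We use the identity $r=\cN(r)$, which holds up to harmless errors $O(\mu^{-M})$. The terms of $w$ with $i\ge2$ or $j\ge3$ carry a factor $a^i\beta^j\le\mu^{-240}$. The term $r^{10}$ has no zero mode. The term $r^{11}$ is linear in the probes, so $0$ is not one of its offsets. By Lemma \ref{zero} and Lemma \ref{support}(b),(e), $r_0^{11}$ is negligible at $t=\Delta$ for $|y|\le\mu/4$. Since $a\beta^2\mu^{-30}=\sigma_-$, it remains to prove that
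\begin{equation}\label{goal}
\|r_0^{12}(\Delta)-\mu^{-30}\cS(\Delta,0)\partial_xG\|_{L^2(|y|\le2\lambda^7)}\lessapprox\mu^{-31}.
\end{equation}

\noindent{\bf Step 1: first-order terms.} Put $A'=r_1^{10}$, $Q'_m=r_m^{01}$ and $W=V+r_0^{00}$. The function $W$ is slow, and $\|W\|_{L^1_yL^\infty_{t,x}}\lessapprox1$ in $|z|\le200$. The linearization of $\cN$ at $r^{00}$ has norm $\lessapprox\mu^{-1}$. Therefore
\begin{equation}\label{first}
\|A'-A\|_\circ+\|Q'_1-Q_1\|_\circ+\|Q_2'-Q_2\|_\circ+\sum_{m\ge3}\|r_m^{10}\|_\circ\lessapprox\mu^{-11}.
\end{equation}
By Lemma \ref{support}, the odd modes of $r^{0j}$ do not meet the nonzero modes of $h^{00}$. Neither does a function that lives in $|S|\le\mu^{-1/3}$, as $Q_2$ does. Induction on the iterates now shows that $r^{01}$ has only the modes $\pm1$ and $\pm2$, that $Q_2'$ lives in $|S|\le\mu^{-1/3}$, and that the offsets of $Q_m'$ lie in $\mathcal I$. In the same way, $r^{10}$ has only the modes $\pm1$ for $z\ge z_0+4\Delta$. In the range
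\begin{equation}\label{range}
6\mu^3(z_0+4\Delta)\le y\le6\lambda^7,
\end{equation}
the cutoffs equal $1$ where these waves live. There $f=A'$, $Q_1'$, $Q_2'$ satisfy, with $m=1,1,2$ respectively,
\begin{equation}\label{free}
\cT_mf=-ie_m^{-1}(Wf),\qquad\|\cT_mf\|_{L^1_yL^2_{t,x}}\lessapprox\mu^{-11}.
\end{equation}

\noindent{\bf Step 2: second-order terms.} Let $f_1=r_1^{02}$, $f_2=r_1^{11}$ and $f_3=r_2^{11}$. The odd modes of $r^{02}$ and $r^{11}$ originate where $Q_2'$ meets an odd mode, that is, in $|z|\lesssim\mu^{-1/3}$, and they travel upwards. By this and Lemma \ref{support}(d), none of them meets the nonzero modes of $h^{00}$, and neither do the even modes of $r^{11}$. Thus $f_1$, $f_2$, $f_3$ are negligible at $z=z_0+4\Delta$, and in the range \eqref{range}
\begin{gather*}
\cT_1f_1=-ie_1^{-1}\big(Q_2'\overline{Q_1'}+Wf_1\big),\qquad\cT_1f_2=-ie_1^{-1}\big(Q_2'\overline{A'}+Wf_2\big),\\
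\cT_2f_3=-ie_2^{-1}\big(A'Q_1'+Wf_3\big).
\end{gather*}
The three products are non-resonant. Write $\zeta=(\tau,\xi)$. For $Q'_{2,\nu}\overline{Q'_{1,\nu'}}$ and for $Q'_{2,\nu}\overline{A'}$, formula \eqref{sym1} gives
$$d:=\eta_2(\zeta)-\eta_1(\zeta')-\eta_1(\zeta-\zeta')=\nu/8+O(\lambda^2/\mu).$$
For $A'Q'_{1,\nu}$ it gives
$$d:=\eta_1(\zeta)+\eta_1(\zeta')-\eta_2(\zeta+\zeta')=-\nu/8+O(\lambda^2/\mu).$$
In each case let $\cB(f,g)$ be the product modified by the bilinear symbol $1/(id)$ in $(t,x)$, cut off to the relevant boxes. It has a Schwartz kernel, and
$$\cT\cB(f,g)=(\text{the product})+\cB(\cT f,g)+\cB(f,\cT g),$$
where each $\cT$ carries the index of the corresponding mode. By \eqref{bern} and \eqref{free}, the last two terms are $\lessapprox\mu^{-20}$ in $L^1_yL^2_{t,x}$. Moreover $\cB(f,g)$ is negligible at $z=z_0+4\Delta$. Hence, for $y\le5\lambda^7$, each $f_l$ equals the sum of the corresponding terms $-ie_m^{-1}\cB$, with an error $\lessapprox\mu^{-21}$. Here the term $Wf_l$, which gains a factor $\lambda^C\mu^{-1}$, is absorbed by repeating the estimate on slightly shrinking ranges of $y$. Using \eqref{sym1} and \eqref{first}, we obtain
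\begin{equation}\label{second}
f_1=-\frac4\mu\sum_\nu\frac{Q_{2,\nu}\overline{Q_1}}\nu,\qquad f_2=-\frac4\mu\sum_\nu\frac{Q_{2,\nu}\bar A}\nu,\qquad f_3=\frac2\mu\sum_\nu\frac{AQ_{1,\nu}}\nu.
\end{equation}
In the norm $\|\cdot\|_\circ$ these main terms are $\lessapprox\mu^{-20}$, and the errors are $\lessapprox\mu^{-21}$.

\smallskip
\noindent{\bf Step 3: the zero mode.} Let $|y|\le4\lambda^7$. By Step 1 and Lemma \ref{support}(d), the coefficient of $a\beta^2$ in $F_0$ is
$$2\,\mathrm{Re}\big(f_1\overline{A'}+f_2\overline{Q_1'}+f_3\overline{Q_2'}\big)+r_0^{00}r_0^{12}.$$
By \eqref{first} and \eqref{second}, the first term equals
\begin{equation}\label{cubic}
\frac2\mu\,\mathrm{Re}\sum_{\nu,\nu'\in\mathcal I}\Big(\frac2{\nu'}-\frac8\nu\Big)Q_{2,\nu}\,\overline{Q_{1,\nu'}}\,\bar A,
\end{equation}
with an error $\lessapprox\mu^{-31}$ in $L^\infty_yL^1_{t,x}$. By \eqref{sym1}, we may replace $A$ by $A(t,x,0)$, and $Q_{m,\nu}$ by $q_{m,\nu}\exp(i\nu\mu^3t-i\nu y/(6m^2))$, with the same error. The resulting function is supported in $|t|\le2\lambda\mu^{-2}$. In the formula for $\cR_+$ we may therefore replace $\cS(\Delta,t')$ by $\cS(\Delta,0)$, with a relative error $\lessapprox\mu^{-2}$.

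The terms of \eqref{cubic} with $\nu\ne\nu'$ have negligible time integral. By \eqref{design} and \eqref{per}, the time integral of the others is
$$-\frac{12}\mu\,\mathrm{Re}\sum_\nu\frac{e^{i\nu y/8}}\nu\int q_{2,\nu}\,q_{1,\nu}\,\overline{A(t,x,0)}\,dt=-\mu^{-30}G.$$
We estimate the errors by Lemma \ref{zero}. The term $r_0^{00}r_0^{12}$ gains a factor $\lambda^C\mu^{-4}$, and is absorbed by iteration on shrinking strips. Since $r_0=-\cR\Theta F_0$, this proves \eqref{goal}. Finally, $\cS(\Delta,0)\partial_xG$ lives in $|y|\le\lambda^6$, so the cutoff in the statement does not affect it.
\end{proof}

\subsection{End of the induction}

\subsubsection*{The solution without signal}
Let $U=v+h^\flat$ on $I_k$. Its error in the BO-ZK equation is $\partial_x((v-V)h^\flat)+O(\mu^{-2M})$. The function $v-V$ vanishes for $t\le\Delta$ and lives in $|y|\le\lambda$. By Lemma \ref{support}(b),(e), the product is negligible.

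\subsubsection*{The solution with signal}
On $[z_0,\Delta]$ let $\tilde U=v+h$. To continue it, we compare with $\tilde v$. By (H2), \eqref{Ek} and Lemma \ref{diff}, we have $\|\tilde v-v\|_*\lessapprox\sigma_-$ on $I_k\cap\{t\le\Delta\}$. Interpolation with (H1) gives, on this interval,
\begin{equation}\label{early}
\|\tilde v-v\|_{H^3}\lessapprox\sigma_-^{1/2},\qquad\|\partial_x(\tilde v-v)^2\|\lesssim\|\tilde v-v\|_*^{3/2}\|\tilde v-v\|_{H^{10}}^{1/2}\lessapprox\sigma_-^{3/2}.
\end{equation}
Another application of Lemma \ref{diff} yields
$$\|(\tilde v-v)(\Delta)-\sigma_-\cS(\Delta,0)\partial_xG\|_*\lessapprox\sigma_-\mu^{-1}.$$
Let $v'$ be the smooth solution with
$$v'(\Delta)=v(\Delta)+\theta(y/\lambda^7)\,w_0(\Delta).$$
By Lemma \ref{deposit}, $\|v'(\Delta)-\tilde v(\Delta)\|_*\le\sigma_-\mu^{-1/2}$. By \eqref{Ek}, we can apply Lemma \ref{compare} in class $k-1$ with $\kappa\le\mu^{-1/2}\mu_-^{500}$. Thus $v'$ exists on $I_k\cap\{t\ge\Delta\}$, and there
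\begin{equation}\label{vprime}
\|v'-\tilde v\|_{H^3}\le\mu^{-1/5}.
\end{equation}
Lemma \ref{reg} also gives $\|v'\|_{H^m}\lesssim\mu^C\lambda^m$ for all $m$. For $t\ge\Delta$ we set
$$\tilde U=\theta(y/\lambda^6)\,v'+\big(1-\theta(y/\lambda^6)\big)h.$$
The jump of $\tilde U$ at $t=\Delta$ is negligible.

We check that the two pieces match. In $\{t\ge\Delta,\ |y|\le\mu/2\}$ we have $h=w_0$, by Lemma \ref{support}(b),(e). On the strips $\lambda\le|y|\le\lambda^7$, the difference $e=v'-w_0$ is negligible at $t=\Delta$, and
$$\cL e+\tfrac12\partial_x\big((v'+w_0)e\big)=O(\mu^{-2M}).$$
We apply \eqref{weight} to $e$, with $(v'+w_0)/2$ in place of $V$. We choose $\varphi=0$ on $\lambda^6/2\le|y|\le4\lambda^6$ and $\varphi=-n\ell$ outside the strips. The Gronwall factor is a power of $\mu$ that is independent of $M$ and $n$. By Bernstein's inequality, $e=O(\mu^{-M-1})$ in $H^6$ on $\lambda^6\le|y|\le2\lambda^6$, provided $M$ is large. The equation is local in $y$. Hence $\tilde U$, like $U$, solves it with an error $O(\mu^{-M-1})$ in $H^3$.

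\subsubsection*{Exact solutions}
Let $\Pi=\theta(|\nabla|/\mu^3)\,\theta(y/\mu^4)$, and define $u^k$ and $\tilde u^k$ by
$$u^k(z_0)=\Pi U(z_0),\qquad\tilde u^k(z_0)=\Pi\tilde U(z_0).$$
The operator $\Pi$ changes these data by negligible terms. Lemma \ref{crude} applies to $U$, and to each of the two pieces of $\tilde U$, with $C_1$ depending only on $B$. We now fix $M$ so large that
\begin{equation}\label{close}
\sup_{I_k}\|u^k-U\|_{H^3}+\sup_{I_k\cap\{t\ge z_0\}}\|\tilde u^k-\tilde U\|_{H^3}\le\mu^{-1000}.
\end{equation}
In particular, the solutions exist on these intervals. By \eqref{small} and \eqref{early}--\eqref{close}, they satisfy (H3) there.

We turn to (H2). By Lemma \ref{support}(a),(d), the function $w(z_0)$ lives in $z\le z_1$, where $\cG\le\sigma$. Its terms with $i\ge2$ are therefore $O(\sigma^2)$ in $L^2$, and its terms with $i=1$ have norm at most $\sigma$. By Lemma \ref{support}(a),(c),(d), the latter have only odd modes and live in $|x|,|y|\le\mu^{7/2}$. Their spectrum lies within distance $2\lambda^2$ of the points $m(3\mu^2,-\mu)$ with $1\le|m|\le2^{J+1}$. We apply $\sigma^{-1}\partial_x^{-1}$ to these terms, cut off smoothly to $|x|,|y|\le\mu^4$, and then cut off smoothly to the frequency region of (H2). This gives $G_k$, with constants $C_m$ that depend only on the cutoffs.

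In particular $\|\tilde u^k(z_0)-u^k(z_0)\|\lesssim\sigma$. By \eqref{Ek} and Lemma \ref{compare} in class $k$, the solution $\tilde u^k$ extends backwards to all of $I_k$, and
\begin{equation}\label{back}
\|\tilde u^k-u^k\|_{H^3}\le\sigma_k^{1/3}\qquad\text{on }I_k\cap\{t\le z_0\}.
\end{equation}
Together with \eqref{early}, this completes the proof of (H3).

Because of $\Pi$, the data at time $z_0$ have norm at most $C_m'\mu^{4m}$ in $H^m$ and in $L^2(\langle y\rangle^{2m}dxdy)$, where $C_m'$ depends only on $\theta$ and $C_*$. Lemma \ref{reg} now gives (H1). The constants obtained in (H1) and (H2) do not depend on those of the preceding step, so they can be taken independent of $k$.

It remains to prove (H4). By \eqref{first},
$$\|w-a(Ae^{i\Phi}+\bar Ae^{-i\Phi})\|_{L^2_{t,x}}\lessapprox a\mu^{-11}\qquad\text{at }y=0.$$
By Lemma \ref{flux}, there is $t^*$ with $|t^*|\le2\lambda\mu^{-2}$ and $\|w(t^*,\cdot,0)\|_{L^2_x}\ge\mu^{-131}$. The spectrum of $w$ lies in $|\xi|\lesssim\mu^2$, $|\eta|\lesssim\mu$. Bernstein's inequality and \eqref{close} give
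$$\|(\tilde u^k-u^k)(t^*)\|_*\ge\mu^{-134}.$$
The time $t^*$ lies after the $k$-th window. For $t\ge0$ we apply Lemma \ref{diff} between $t$ and $t^*$, and use \eqref{Ek}. This gives $\mu^{-134}\lesssim\mu^{500}\|(\tilde u^k-u^k)(t)\|$, which implies (H4). The induction is complete.

\subsection{Passage to the limit}

We return to the original time variable. By (H3), \eqref{interp} and \eqref{Pnorm}, for $0\le s<1/4$ and $0<\alpha<1$,
$$\sup_{[0,T]}\|u^k-u^{k-1}\|_{H^s\cap C^\alpha}\lesssim\mu_k^{2s-\frac12+o(1)}+\mu_k^{2\alpha-2+o(1)}+\mu_k^{-1/6}.$$
The same bound holds for $\tilde u^k$. Hence both sequences converge, and (iii) holds if $\mu_0$ is large. Convergence in $C([0,T];L^2)$ allows us to pass to the limit in the equation and in the conservation law. Property (i) follows from \eqref{back}, which holds on $[-t_k,t_k]$.

Given $t\in(0,T]$, choose $k$ with $t_{k-1}\le t$. The pumps cancel in the difference $\tilde u-u$. By (H3) and (H4),
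$$\|\tilde u(t)-u(t)\|\ge\mu_k^{-700}-2\sum_{j>k}\mu_j^{-1/6}\ge\mu_k^{-700}-4\mu_k^{-B/6}>0.$$
This proves (ii) and completes the proof of Theorem \ref{main}. \qed

\section{Proof of Theorem \ref{ill}}\label{sec4}

Suppose that such a map $\Psi$ exists. Choose a Schwartz function $\phi_0\in\mathcal O$. By Theorem A it generates a smooth solution $u^0$ on some interval $[0,T_0]$ with $0<T_0\le\min(T,1)$. Apply Theorem \ref{main} on $[0,T_0]$, with $s_0=s$ and with $\varepsilon_0$ so small that $\phi=u(0)=\tilde u(0)$ belongs to $\mathcal O$.

Both $u^k(0)$ and $\tilde u^k(0)$ converge to $\phi$ in $H^s(\R^2)$. By continuity, the restriction of $\Psi(\phi)$ to $(0,T_0)\times\R^2$ equals both $\lim u^k=u$ and $\lim\tilde u^k=\tilde u$. This contradicts Theorem \ref{main}(ii). \qed

\begin{thebibliography}{99}

\bibitem{be} T. B. Benjamin, Internal waves of permanent form in fluids of great depth, {\em J. Fluid Mech.} 29, 559--592, 1967.

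\bibitem{Choi} H. Choi, Nonuniqueness of solutions to 2D incompressible Euler equations with unbounded vorticity, arXiv:2610.37653, 2026.

\bibitem{Ch} M. Christ, Nonuniqueness of weak solutions of the nonlinear Schr\"odinger equation, arXiv:math/0503366, 2005.

\bibitem{CoP} M. P. Coiculescu and S. Palasek, Non-uniqueness of smooth solutions of the Navier-Stokes equations from critical data, arXiv:2503.14699, 2025.

\bibitem{CP1} A. Cunha and A. Pastor, The IVP for the Benjamin-Ono-Zakharov-Kuznetsov equation in weighted Sobolev spaces, {\em J. Math. Anal. Appl.} 417, 660--693, 2014.

\bibitem{CP2} A. Cunha and A. Pastor, The IVP for the Benjamin-Ono-Zakharov-Kuznetsov equation in low regularity Sobolev spaces, {\em J. Differential Equations} 261, 2041--2067, 2016.

\bibitem{EP} A. Esfahani and A. Pastor, Ill-posedness results for the (generalized) Benjamin-Ono-Zakharov-Kuznetsov equation, {\em Proc. Amer. Math. Soc.} 139, 943--956, 2011.

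\bibitem{Fr} D. H. Froula et al., Spatiotemporal control of laser intensity, {\em Nature Photonics} 12, 262--265, 2018.

\bibitem{GMPR} N. Gismondi, K. Ma, M. Pathak, and A. F. Radu, Non-unique solutions to the periodic gKdV equation, arXiv:2606.06916, 2026.

\bibitem{Gr} E. Grenier, On the nonlinear instability of Euler and Prandtl equations, {\em Comm. Pure Appl. Math.} 53, 1067--1091, 2000.

\bibitem{HQSZ} T. Y. Hou, X. Qin, P. Song, and W. Zhang, A viscous cascade construction of nonunique Leray-Hopf solutions to the unforced 3D Navier-Stokes equations, arXiv:2611.06117, 2026.

\bibitem{IK} A. D. Ionescu and C. E. Kenig, Global well-posedness of the Benjamin-Ono equation in low-regularity spaces, {\em J. Amer. Math. Soc.} 20, 753--798, 2007.

\bibitem{Jorge} M. C. Jorge, G. Cruz-Pacheco, L. Mier-y-Teran-Romero, and N. F. Smyth, Evolution of two-dimensional lump nanosolitons for the Zakharov-Kuznetsov and electromigration equations, {\em Chaos} 15, 037104, 2005.

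\bibitem{Ka} T. Kato, On the Cauchy problem for the (generalized) Korteweg-de Vries equation, {\em Adv. Math. Suppl. Stud.} 8, 93--128, 1983.

\bibitem{KLV} R. Killip, T. Laurens, and M. Vi\c san, Sharp well-posedness for the Benjamin-Ono equation, {\em Invent. Math.} 236, 999--1054, 2024.

\bibitem{Ki} S. Kinoshita, Global well-posedness for the Cauchy problem of the Zakharov-Kuznetsov equation in 2D, {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 38, 451--505, 2021.

\bibitem{KT} H. Koch and N. Tzvetkov, On the local well-posedness of the Benjamin-Ono equation in $H^s(\R)$, {\em Int. Math. Res. Not.} 2003, 1449--1464, 2003.

\bibitem{Latorre} J. C. Latorre, A. A. Minzoni, N. F. Smyth, and C. A. Vargas, Evolution of Benjamin-Ono solitons in the presence of weak Zakharov-Kuznetsov lateral dispersion, {\em Chaos} 16, 043103, 2006.

\bibitem{Lo} E. N. Lorenz, The predictability of a flow which possesses many scales of motion, {\em Tellus} 21, 289--307, 1969.

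\bibitem{N1} A. C. Nascimento, On special regularity properties of solutions of the Benjamin-Ono-Zakharov-Kuznetsov (BO-ZK) equation, {\em Commun. Pure Appl. Anal.} 19, 4285--4325, 2020.

\bibitem{N2} A. C. Nascimento, On the local well-posedness of the Benjamin-Ono-Zakharov-Kuznetsov equation, arXiv:2609.02423, 2026.

\bibitem{ono} H. Ono, Algebraic solitary waves in stratified fluids, {\em J. Phys. Soc. Japan} 39, 1082--1091, 1975.

\bibitem{RV} F. Ribaud and S. Vento, Local and global well-posedness results for the Benjamin-Ono-Zakharov-Kuznetsov equation, {\em Discrete Contin. Dyn. Syst.} 37, 449--483, 2017.

\bibitem{Tu} D. Turnbull et al., Raman amplification with a flying focus, {\em Phys. Rev. Lett.} 120, 024801, 2018.

\end{thebibliography}
\end{document}
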